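\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\DD}{\mathrm{D}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\git}{/\!\!/}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
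\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Limits of coupled K\"ahler--Einstein metrics]{On Gromov--Hausdorff limits and the compact moduli of coupled K\"ahler--Einstein Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the Gromov--Hausdorff limits of coupled K\"ahler--Einstein metrics on Fano manifolds, and we prove that these limits compactify the moduli space to a proper algebraic space. The limits of the individual metrics are birational projective varieties which need not be homeomorphic, and cone singularities can appear along divisors. A criterion in terms of the coupled stability threshold allows one to compute limits.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

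\section{Introduction}\label{s:intro}

Let $X$ be a complex Fano manifold of dimension $n$, and let $L_1,\dots,L_k$ be ample $\Q$-line bundles whose sum is $-K_X$. K\"ahler forms $\omega_i\in c_1(L_i)$ form a \emph{coupled K\"ahler--Einstein metric} (cKE metric) in the sense of Hultgren and Witt Nystr\"om \cite{HWN} when
\[
\Ric\omega_i=\omega_1+\cdots+\omega_k\qquad(1\le i\le k).
\]
Such a metric is unique up to automorphisms \cite{HWN}. Fujita and Hashimoto \cite{FH} proved that it exists exactly when $(X;\{L_i\})$ is reduced uniformly coupled Ding stable, and they expressed this condition by a coupled stability threshold. Further existence criteria are given in \cite{AN}. These results concern one manifold at a time.

For $k=1$, a main use of the Yau--Tian--Donaldson correspondence has been the study of degenerations and moduli. Donaldson and Sun \cite{DS} showed that Gromov--Hausdorff limits of K\"ahler--Einstein Fano manifolds are K\"ahler--Einstein $\Q$-Fano varieties. By the work of Spotti--Sun--Yao \cite{SSY}, Li--Wang--Xu \cite{LWX} and Odaka \cite{Oda}, these limits form a proper algebraic space.

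We prove the corresponding theorems for every $k$. The statement of \cite{DS} does not carry over literally. The Ricci curvature of $\omega_i$ has no upper bound, each $\omega_i$ has a limit space $Z_i$ of its own, and in general there is no $\Q$-Fano variety with a decomposition of its anticanonical class which carries the limit. The correct limit object is a \emph{coupled Fano model} (Definition \ref{d:model}). It consists of a smooth projective variety $Y$, big and semiample $\Q$-line bundles $L_i$ with ample models $\pi_i\colon Y\to Z_i$, and a sub-klt boundary $B$, such that
\[
K_Y+B+\sum_{i=1}^kL_i\sim_\Q0,\qquad \pi_{i*}B\ge0\quad(1\le i\le k).
\]
The varieties $Z_i$ share a smooth Zariski open subset $Z^\circ$ on which $B=0$.

Fix positive integers $n,k,\ell$. Let $M$ be the set of isomorphism classes of $n$-dimensional tuples $(X;\{L_i\}_{i=1}^k)$ which admit a cKE metric and for which every $\ell L_i$ is a line bundle. No assumption is made on automorphism groups. Our main results are the next two theorems.

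\begin{thm}\label{t:limit}
Let $(X_\nu;\{L_{i,\nu}\})$ be a sequence in $M$, with cKE metrics $(\omega_{i,\nu})$. After passing to a subsequence, there is a coupled Fano model $(Y,B;\{L_i\})$ with the following properties.
\begin{enumerate}
\item There are positive currents $\omega_i\in c_1(L_i)$ with bounded potentials such that
\[
\Ric\omega_i=\omega_1+\cdots+\omega_k+[B]\qquad(1\le i\le k).
\]
They are K\"ahler forms on $Z^\circ$, and $\omega_{i,\nu}\to\omega_i$ smoothly on compact subsets of $Z^\circ$.
\item For each $i$, the spaces $(X_\nu,\omega_{i,\nu})$ converge in the Gromov--Hausdorff sense to the metric completion of $(Z^\circ,\omega_i)$. This completion is homeomorphic to $Z_i$.
\item The solution in {\rm(1)} is unique up to automorphisms of the model, and the automorphism group of the model is reductive.
\end{enumerate}
\end{thm}

Let $\overline M\supset M$ be the set of isomorphism classes of the models which arise in this way. As for $k=1$, we topologize it by convergence of the embeddings given by orthonormal bases (\S\ref{s:moduli}). This refines Gromov--Hausdorff convergence by remembering the complex structure.

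\begin{thm}\label{t:moduli}
The space $\overline M$ underlies a weakly normal proper algebraic space over $\C$, and $M$ is Zariski open and dense in it. For each $i$, the completion of $(Z^\circ,\omega_i)$ varies continuously over $\overline M$ in the Gromov--Hausdorff topology.
\end{thm}

The third result describes limits algebraically. It uses \emph{fillings} of a family (Definition \ref{d:filling}), in which each $L_i$ has its own total space. This parallels the use of different total spaces for test configurations in \cite{FH}. We write $\delta$ for the coupled stability threshold.

\begin{thm}\label{t:curve}
Let $0\in T$ be a pointed smooth algebraic curve, and let $(X_t;\{L_{i,t}\})$ be a smooth projective family of Fano manifolds with decompositions over $T\setminus\{0\}$.
\begin{enumerate}
\item Assume that the fibers over some sequence $t_\nu\to0$ admit cKE metrics. Then so do all fibers over a punctured neighborhood of $0$, and they have a single limit in $\overline M$ as $t\to0$. After a finite base change, this limit is the central fiber of a filling. It satisfies $\delta\ge1$.
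\item Assume that there is a filling whose central fiber satisfies $\delta>1$. Then the assumption of {\rm(1)} holds, and the limit is this central fiber.
\end{enumerate}
\end{thm}

Both new phenomena already occur for cubic surfaces (Appendix \ref{s:cubic}). Smooth cKE metrics can converge to a K\"ahler--Einstein metric with a cone angle along a $(-2)$-curve. Also, two members of the same cKE tuple can have limits which are not homeomorphic.

Our analytic input is the theorem of Liu and Sz\'ekelyhidi \cite{LS}, which produces each $Z_i$ separately. The metrics $\omega_i$ share a volume form, and we use it to link the $Z_i$ and to find $B$. Uniqueness rests on Berndtsson's theorem \cite{Bn} in the form given in \cite{BBEGZ}. Proposition \ref{p:polystable} adapts an argument of Berman \cite{Bm}. The use of slices follows \cite{Don,LWX,Oda}, but we need a different parameter space, since the Hilbert points of the $Z_i$ do not record the birational maps between them. We also avoid the conical continuity method of \cite{SSY,LWX}, by showing directly that the set of limits is analytic in each slice quotient. The comparison of fillings adapts an idea of Blum and Xu \cite{BX}, and the existence statement in Theorem \ref{t:curve} (2) uses \cite{FH}.

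We do not prove that $\overline M$ is projective. We also do not prove that every smoothable model with a cKE metric lies in $\overline M$; Theorem \ref{t:curve} gives this when $\delta>1$.

We work over $\C$. We normalize $dd^c$ so that $dd^c\log|x|^2$ represents $c_1(\sO(1))$ on projective space.

\section{Coupled Fano models}\label{s:models}

In this section, we define the limit objects and construct a projective parameter space for them.

\begin{definition}\label{d:model}
A \emph{coupled Fano model} $(Y,B;\{L_i\}_{i=1}^k)$ consists of a smooth projective variety $Y$, big and semiample $\Q$-line bundles $L_i$ with ample models $\pi_i\colon Y\to Z_i$, and a $\Q$-divisor $B$ with simple normal crossing support, such that:
\begin{enumerate}
\item $K_Y+B+\sum_iL_i\sim_\Q0$;
\item every coefficient of $B$ is less than $1$;
\item $\pi_{i*}B\ge0$ for every $i$.
\end{enumerate}
We identify a model with its crepant pullbacks to higher resolutions. Let $Z^\circ$ be the set of points of $Z_1^{\reg}\setminus\operatorname{Supp}\pi_{1*}B$ at which all the maps $Z_1\dashrightarrow Z_i$ are local isomorphisms. We view it as an open subset of every $Z_i$.
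\end{definition}

A Fano manifold with a decomposition is a model with $Y=Z_i=Z^\circ$.

\begin{lemma}\label{l:vanishing}
Set $R:=-\lfloor B\rfloor$. Then $R$ is effective and is exceptional over every $Z_i$. For a nef line bundle $N$ on $Z_i$, we have $H^q(Y,R+\pi_i^*N)=0$ for $q>0$, and
\[
h^0(Z_i,N)=\chi(Y,R+\pi_i^*N).
\]
In particular, $h^0(Y,R)=1$, $H^1(Z_i,\sO_{Z_i})=0$, and $\operatorname{Pic}(Z_i)$ is torsion free.
\end{lemma}

\begin{proof}
The first assertion follows from conditions (2) and (3). Since $R\sim_\Q K_Y+\{B\}+\sum_jL_j$, the vanishing is the Kawamata--Viehweg theorem. The rest follows from $\pi_{i*}\sO_Y(R)=\sO_{Z_i}$; note that a torsion line bundle has $h^0=\chi(Y,R)=1$.
\end{proof}

For a cKE metric on a member of $M$, we have $\Ric\omega_i\ge\omega_i$ and $(\ell L_i)^n\ge1$. So the diameter is bounded above and the volume is bounded below, and the next theorem applies.

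\begin{thm}[{\cite[Theorems 1.1 and 1.2]{LS}, following \cite[\S4]{DS}}]\label{t:LS}
There are a multiple $m$ of $\ell$ and a constant $C$, depending only on $n$ and $\ell$, with the following property. For every member of $M$ and every $i$, an $L^2$-orthonormal basis of $H^0(X,mL_i)$ defines an embedding, and its Bergman function lies in $[C^{-1},C]$. Only finitely many Hilbert polynomials occur. Any sequence of these embedded manifolds has a subsequence which converges to a normal projective variety $Z_i$. Along it, the embeddings converge to a homeomorphism from the Gromov--Hausdorff limit onto $Z_i$.
\end{thm}

The convergence also holds in the Hilbert scheme. To see this, apply Hironaka's lemma \cite[III.9.11 and III.9.12]{Har} to a curve through the limit point whose general member is smooth.

We fix $m$. It suffices to treat one tuple $(p_1,\dots,p_k)$ of Hilbert polynomials of $(X,mL_i)$ at a time, so we fix that too. Let $V_i=\C^{p_i(1)}$ be the space of linear forms on a projective space $\pr_i$. Set
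\[
V:=V_1\otimes\cdots\otimes V_k,\quad G:=\prod_i\mathrm{SL}(V_i),\quad \K:=\prod_i\mathrm{SU}(V_i),
\]
and let $\theta_i:=\frac1m dd^c\log|x|^2$ on $\pr_i$.

\begin{definition}\label{d:framed}
A \emph{framed model} is a model together with embeddings $Z_i\subset\pr_i$ by complete linear systems, with Hilbert polynomials $p_i$ and $\sO(1)=mL_i$, such that $mK_Y\otimes\sO(1,\dots,1)$ has a rational section $\Omega$ with divisor $-mB$.
\end{definition}

The section $\Omega$ is unique up to a scalar. Using the Fubini--Study metrics, it defines a measure $|\Omega|^{2/m}$. Condition (2) of Definition \ref{d:model} says that this measure is finite. Condition (3) for $i=1$ says that $F(t):=t\,\Omega^{-1}$ defines a linear map
\[
F\colon V\to H^0(Z_1^{\reg},-mK_{Z_1}).
\]
In a chart of $Z_1^{\reg}$, the map $F$ is a holomorphic function whose values are decomposable tensors in $V^*$. The map $[F]$ is the rational map $Z_1\dashrightarrow\prod_i\pr_i$ followed by the Segre embedding, and
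\begin{equation}\label{e:density}
|\Omega|^{2/m}=|F|^{-2/m}\,dV.
\end{equation}
Hence $Z_1$ and $F$ determine the framed model.

Let $H_i$ be the reduced Hilbert scheme of $\pr_i$ with polynomial $p_i$. Fix $a\ge(n+1)m$ so large that the spaces $H^0(Z,\sO(a))$ form a vector bundle $\mathcal E$ on $H_1$. An element $w\in\bigwedge^{n+1}V_1$ has a Wronskian $\Wr(w)$, which is a section of $K_{Z_1}\otimes\sO(n+1)$ on $Z_1^{\reg}$. Since $Z_1$ is normal, we get a linear map
\begin{gather*}
\Phi\colon\mathbb T:=\operatorname{Sym}^m\Big(\bigwedge\nolimits^{n+1}V_1\Big)\otimes V\otimes\operatorname{Sym}^{a-(n+1)m}V_1\to H^0(Z_1,\sO(a)),\\
\Phi(w_1\cdots w_m\otimes t\otimes f):=\Wr(w_1)\cdots\Wr(w_m)\,F(t)\,f.
\end{gather*}
Let $\pr(\operatorname{Hom}(\mathbb T,\mathcal E))\to H_1$ be the bundle of lines, and set
\[
\sP:=\pr(\operatorname{Hom}(\mathbb T,\mathcal E))\times H_2\times\cdots\times H_k.
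\]
This is a projective scheme with a $G$-action and an ample $G$-linearized line bundle. A framed model gives the point $(Z_1,[\Phi],Z_2,\dots,Z_k)$ of $\sP$.

Let $x$ be a smooth point of some $Z\in H_1$. The universal family is smooth over $H_1$ near $x$. So the parts near $x$ of all nearby $Z'\in H_1$ are parametrized by one ball, continuously in $Z'$. We call these parametrizations \emph{charts}. Choose $w$ and $f$ such that $\Wr(w)$ and $f$ do not vanish at $x$. In a small chart, we then have
\begin{equation}\label{e:recover}
F(t)=\frac{\Phi(w^m\otimes t\otimes f)}{\Wr(w)^m f}.
\end{equation}
Thus framed models form a subset of $\sP$. Two of them are isomorphic exactly when they lie in one $G$-orbit. The stabilizer $G_y$ is the automorphism group of $y$, up to the finite center of $G$.

Let $\sS\subset\sP$ be the set of framed Fano manifolds with a decomposition for which every $\ell L_i$ is a line bundle. It is locally closed and carries a smooth family. Indeed, it is cut out by the following conditions, each of which is open or closed once the earlier ones hold:
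\begin{itemize}
\item $Z_1$ is a Fano manifold, and $\Phi$ comes from a linear map $F$;
\item $F$ vanishes nowhere, and its values are decomposable;
\item the first factor of $[F]$ is the given embedding;
\item the other factors are embeddings by complete linear systems, and their images are the $Z_i$;
\item each $\sO(1)$ is divisible by $m/\ell$ in $H^2(Z_1,\mathbb Z)$.
\end{itemize}

\begin{definition}\label{d:cKE}
On a framed model, let $u=(u_i)$ be a tuple of bounded $\theta_i$-psh functions on the $Z_i$. Set $\omega_i:=\theta_i+dd^cu_i$ and $\MA_i(u_i):=\omega_i^n/(L_i^n)$. Let $\mu_u$ be the probability measure proportional to $e^{-\sum_iu_i}|\Omega|^{2/m}$. We call $u$, or $(\omega_i)$, a \emph{cKE metric} if
\begin{equation}\label{e:cKE}
\MA_1(u_1)=\cdots=\MA_k(u_k)=\mu_u.
\end{equation}
The frame is \emph{unitary} for $u$ if the norm $\int|s|^2_{\mathrm{FS}}e^{-mu_i}d\mu_u$ on each $V_i$ is a multiple of the standard one.
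\end{definition}

None of these measures charges a proper subvariety, so \eqref{e:cKE} can be read on $Z^\circ$. It is the meaning of the equation in Theorem \ref{t:limit} (1). Let $\sB\subset\sS$ be the set of points whose frame is unitary for some smooth cKE metric. Let $\overline\sB$ be its closure in $\sP$ for the Euclidean topology.

\section{The limits of coupled K\"ahler--Einstein metrics}\label{s:limits}

In this section, we prove parts (1) and (2) of Theorem \ref{t:limit}. Since $\sP$ is compact, they follow from the next statement.

\begin{proposition}\label{p:limit}
Let $b_\nu\in\sB$ converge to $z\in\sP$. Then $z$ is a framed model, and its frame is unitary for some cKE metric. Along a subsequence, the convergence statements in Theorem \ref{t:limit} {\rm(1)} and {\rm(2)} hold.
\end{proposition}

\begin{proof}
We pass to subsequences freely. Let $X_\nu$ be the manifold of $b_\nu$. By Theorem \ref{t:LS}, the subschemes $Z_i\subset\pr_i$ given by $z$ are normal varieties. Moreover $\omega_{i,\nu}=\theta_i+dd^cu_{i,\nu}$ with $|u_{i,\nu}|\le C$, where $e^{-mu_{i,\nu}}$ is the Bergman function. Let $\mu_\nu$ be the common normalized volume form. Scale $\Omega_\nu$ so that
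\[
\mu_\nu=e^{-\sum_iu_{i,\nu}}|\Omega_\nu|^{2/m}.
\]

\begin{claim}\label{c:tight}
Let $\sigma$ be a form of degree $d$ on $\pr_i$ which does not vanish identically on $Z_i$. Scale it so that $f_\nu:=\log|\sigma|^2_{\mathrm{FS}}-dm\,u_{i,\nu}\le-1$. Then, with gradients taken for $\omega_{i,\nu}$,
\[
\int|f_\nu|\,d\mu_\nu\le C,\qquad\int|\nabla\log(-f_\nu)|^2d\mu_\nu\le C
\]
for large $\nu$. In particular, $\mu_\nu(|\sigma|_{\mathrm{FS}}<\varepsilon)\to0$ as $\varepsilon\to0$, uniformly in $\nu$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c:tight}]
We have $\Delta f_\nu\ge-C$ and $\sup f_\nu\ge-C$. The bounds on Ricci curvature, diameter and volume give a uniform lower bound for the Green function, and this yields the first inequality. For the second, multiply $-\Delta f_\nu\le C$ by $-1/f_\nu\in[0,1]$ and integrate by parts.
\end{proof}

\emph{Step 1: the limit of $\Omega_\nu$.}
Choose scalars $c_\nu$ with $c_\nu\Phi_\nu\to\Phi\ne0$. By \eqref{e:recover}, the functions $c_\nu F_\nu$ converge locally uniformly in the charts of $Z_1^{\reg}$. The limit is a nonzero algebraic map $F\colon V\to H^0(Z_1^{\reg},-mK_{Z_1})$ with decomposable values. By \eqref{e:density}, the density of $\mu_\nu$ is comparable to $|c_\nu|^{2/m}$ on each compact subset of $Z_1^{\reg}\cap\{F\ne0\}$.

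The total mass is $1$, so $c_\nu$ is bounded. Apply Claim \ref{c:tight} to a form vanishing on $Z_1^{\mathrm{sing}}\cup\{F=0\}$. It shows that one such compact subset carries mass at least $1/2$, so $c_\nu$ is bounded away from $0$. We may therefore take $c_\nu=1$.

Let $W\subset\prod_i\pr_i$ be the closure of the image of $[F]$. It is birational to $Z_1$, and $F$ defines a rational section $\Omega$ on a resolution $Y$ of $W$. In the charts of $Z_1^{\reg}\cap\{F\ne0\}$, the pairs $(X_\nu,\Omega_\nu)$ converge smoothly to $(W,\Omega)$.

\emph{Step 2: the projections $W\to Z_j$ are birational.}
The image of $W$ in $\pr_j$ lies in $Z_j$. If it were smaller, we could choose $\sigma$ vanishing on it but not on $Z_j$. Then $|\sigma|_{\mathrm{FS}}$ would tend to $0$ uniformly on sets of mass at least $1/2$. This contradicts Claim \ref{c:tight} for the index $j$, which concerns the same measure $\mu_\nu$. Thus $W\to Z_j$ is generically finite.

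Suppose that its degree is at least $2$. Then two disjoint balls in the region of smooth convergence map isomorphically onto one ball in $Z_j^{\reg}$. For large $\nu$, the corresponding disjoint balls in $X_\nu$ have overlapping images in a chart of $X_\nu\subset\pr_j$. This is impossible, because $X_\nu\to\pr_j$ is injective.

Put $B:=-\frac1m\operatorname{div}\Omega$, choosing $Y$ so that its support has simple normal crossings. By Fatou's lemma, $|\Omega|^{2/m}$ has finite mass, so the coefficients of $B$ are less than $1$. Since $F$ is regular, $\pi_{1*}B\ge0$. Step 1 with $j$ in place of $1$ produces the same $\Omega$, and gives $\pi_{j*}B\ge0$. Hence we have a coupled Fano model.

\emph{Step 3: smooth convergence.}
Since $\Ric\omega_{i,\nu}\ge0$, the Chern--Lu inequality gives
\[
\Delta_{\omega_{i,\nu}}\big(\log\tr_{\omega_{i,\nu}}\theta_i-Au_{i,\nu}\big)\ge\tr_{\omega_{i,\nu}}\theta_i-An
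\]
for a fixed $A\gg0$. By the maximum principle, $\theta_i\le C\omega_{i,\nu}$. On a compact subset of $Z^\circ$, the volume forms are bounded, so every $\omega_{i,\nu}$ is uniformly equivalent to a fixed metric. The potentials are then bounded in $C^{1,\alpha}$, and so are the densities in \eqref{e:cKE}. The $C^{2,\alpha}$ estimate of \cite{Wan} and Schauder estimates bound all derivatives.

The limits $u_i$ are bounded, so they extend to $\theta_i$-psh functions on the normal varieties $Z_i$. By Claim \ref{c:tight}, no mass is lost. Hence $u$ solves \eqref{e:cKE}, and the standard basis of $V_i$ remains orthonormal. In particular, $Z_i$ spans $\pr_i$. By Lemma \ref{l:vanishing}, $h^0(Z_i,\sO(j))$ is a polynomial in $j\ge0$, so $h^0(Z_i,\sO(1))=p_i(1)$. Thus $z$ is a framed model.

\emph{Step 4: distances.}
Fix $i$. Take $x,y\in Z^\circ$ and points $x_\nu\to x$, $y_\nu\to y$ of $X_\nu$. Let $d^\circ$ be the length distance of $(Z^\circ,\omega_i)$. Smooth convergence gives $\limsup d_\nu(x_\nu,y_\nu)\le d^\circ(x,y)$.

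Choose $\sigma$ vanishing on $Z_i\setminus Z^\circ$ but not at $x$ or $y$, and fix a small $\varepsilon>0$. Apply the segment inequality \cite[Theorem 2.11]{CC} to $|\nabla\log(-f_\nu)|$, using Claim \ref{c:tight}. We get a minimal geodesic from $B(x_\nu,\varepsilon)$ to $B(y_\nu,\varepsilon)$ on which $\log(-f_\nu)\le C_\varepsilon$. These geodesics stay over a compact subset of $Z^\circ$. Hence
\[
d^\circ(x,y)\le\liminf d_\nu(x_\nu,y_\nu)+4\varepsilon.
\]
So $(Z^\circ,d^\circ)$ embeds isometrically in the Gromov--Hausdorff limit. By Theorem \ref{t:LS}, that limit is homeomorphic to $Z_i$, and $Z^\circ$ is dense in it.
\end{proof}

\section{The coupled Ding functional of a model}\label{s:ding}

In this section, we fix a framed model $y$. For tuples of bounded psh potentials, set
\[
\DD(u):=-\log\int e^{-\sum_iu_i}|\Omega|^{2/m}-\sum_i\EE_i(u_i),
\]
where $\EE_i$ is the Monge--Amp\`ere energy, normalized by $\EE_i(c)=c$ for constants $c$. We use two standard facts \cite{BBGZ,BBEGZ,Bn}. First,
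\begin{equation}\label{e:concave}
\EE_i(v_i)-\EE_i(u_i)\le\int(v_i-u_i)\MA_i(u_i),
\end{equation}
with equality only if $v_i-u_i$ is constant. Second, two bounded potentials are joined by a bounded geodesic. It is Lipschitz in time, and $\EE_i$ is affine along it.

For $g\in G$, put $\varphi_{g,i}:=\frac1m\log(|g_ix|^2/|x|^2)$. For $g\in G_y$, put $g^*u:=u\circ g+\varphi_g$. The difference $\DD(g^*u)-\DD(u)$ does not depend on $u$, and it defines a homomorphism $G_y\to\R$. So $\DD$ is $G_y$-invariant whenever it is bounded below.

\begin{thm}[{\cite{Bn}, \cite[Appendix C]{BBEGZ}}]\label{t:berndtsson}
Let $N$ be a line bundle on a compact K\"ahler manifold $Y$ such that $H^0(K_Y+N)=\C s$ and $H^1(K_Y+N)=0$. Assume that $N\sim_\Q L+\Delta$, where $L$ is semipositive and $\Delta$ is a simple normal crossing divisor with coefficients in $[0,1)$. Let $\tau_t$ be bounded metrics on $L$, for $t$ in a vertical strip, which are jointly psh, depend only on $\operatorname{Re}t$, and are Lipschitz in $t$. Put $\phi_t:=\tau_t+\phi_\Delta$, where $\phi_\Delta$ is the singular metric of $\Delta$. Then $-\log\int|s|^2e^{-\phi_t}$ is convex. If it is affine, then there is a holomorphic vector field $\xi$ on $\{s\ne0\}$ with
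\[
(\mathcal L_\xi+\partial/\partial t)\,dd^c\phi_t=0.
\]
\end{thm}

By Lemma \ref{l:vanishing}, this applies with $N=R-K_Y$, $L=\sum_iL_i$ and $\Delta=\{B\}$. Hence $\DD$ is convex along tuples of geodesics. By \eqref{e:concave}, its initial derivative at a cKE metric is nonnegative. Thus every cKE metric minimizes $\DD$.

\begin{proposition}[{cf.\ \cite[Theorem 1.5]{HWN}}]\label{p:rigid}
Let $(u^t)_{0\le t\le1}$ be a tuple of bounded geodesics. Assume that $u^0$ is a cKE metric and that $\DD(u^t)$ is constant. Then there is $\xi\in\operatorname{Lie}G_y$ such that, for all $i$, $t\in[0,1]$ and $s\in\R$,
\[
\exp(t\xi)^*\omega_i^t=\omega_i^0,\qquad\exp(\sqrt{-1}s\xi)^*\omega_i^0=\omega_i^0.
\]
\end{proposition}

\begin{proof}
Theorem \ref{t:berndtsson} gives a vector field $\xi$ on $Y\setminus\operatorname{Supp}R$. The divisor $R$ is exceptional over \emph{every} $Z_i$, so $\xi$ extends to every $Z_i$ by normality. Its flow preserves $\sO(1)$, since $H^1(Z_i,\sO_{Z_i})=0$. Thus $\xi$ is an element of $\operatorname{Lie}G$ tangent to the image of $Y$ in $\prod_i\pr_i$.

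On $Z_1^{\reg}$, the current $dd^c\phi_t$ equals $\Ric\mu_{u^t}$ outside a subset of codimension two. The equation for $\xi$ extends across this subset. Its real and imaginary parts give
\[
g^*\Ric\mu_v=\Ric\mu_{u^0}\quad\text{for}\quad(g,v)=(\exp(t\xi),u^t)\ \text{and}\ (\exp(\sqrt{-1}s\xi),u^0).
\]
Pluriharmonic functions on $Z_1^{\reg}$ are constant, so $g^*\mu_v=\mu_{u^0}$. The potentials are bounded, so the rational function $g^*\Omega/\Omega$ is bounded, and hence constant. Therefore $g\in G_y$. After adding a constant to $v_1$, we also have $\sum_ig^*v_i=\sum_iu_i^0$.

Since $\DD(g^*v)=\DD(v)=\DD(u^0)$, we get
\[
\sum_i\big(\EE_i(g^*v_i)-\EE_i(u_i^0)\big)=0=\sum_i\int(g^*v_i-u_i^0)\,d\mu_{u^0}.
\]
So equality holds in \eqref{e:concave} for each $i$, and $g^*v_i-u_i^0$ is constant.
\end{proof}

\begin{corollary}\label{c:unique}
If $y$ has a cKE metric, then it is unique up to $G_y$, and $G_y$ is reductive. Two points of $\overline\sB$ in one $G$-orbit lie in one $\K$-orbit.
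\end{corollary}

\begin{proof}
The functional $\DD$ is constant on the geodesic between two cKE metrics, so Proposition \ref{p:rigid} gives uniqueness. The subgroup $I\subset G_y$ fixing $(\omega_i)$ is compact, since it preserves the $L^2$ norms on the $V_i$. Apply the proposition to $u$ and $g^*u$. It shows that every $g\in G_y$ lies in $I\cdot\exp(\sqrt{-1}\operatorname{Lie}I)$. So $I$ is Zariski dense in $G_y$, and $G_y$ is reductive.

By uniqueness, two points of $\overline\sB$ in one orbit are related by an element of $G$ which matches their cKE metrics. Both frames are unitary, so this element lies in $\K$.
\end{proof}

This completes the proof of Theorem \ref{t:limit}. We next bound $\DD$ by an algebraic quantity. Let $\sP^\circ\subset\sP$ be the open set on which $Z_1$ is integral.

\begin{lemma}\label{l:line}
There are a $G$-linearized line bundle $\sD$ on $\sP$, a continuous norm on it, and a constant $c>0$ with the following property. For a framed model $y$, a nonzero vector $\epsilon\in\sD_y$ and a compact set $\mathcal C\subset\sP^\circ$, there is a constant $C$ such that
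\[
\DD(\varphi_g)\le c\log\|g\epsilon\|+C\qquad\text{whenever }gy\in\mathcal C.
\]
\end{lemma}

\begin{proof}
Cover $\mathcal C$ by finitely many open sets on which \eqref{e:recover} applies. On the corresponding charts, the function $F$ attached to $g\Phi$ is bounded by $C\|g\Phi\|$. By \eqref{e:density},
\[
\int e^{-\sum_i\varphi_{g,i}}|\Omega|^{2/m}=\int|g_*\Omega|^{2/m}\ge C^{-1}\|g\Phi\|^{-2/m}.
\]
Let $\Ch_i$ be the Chow form of $Z_i$, and let $d_i:=\deg Z_i$. The Chow norm formula \cite{Zh} gives
\begin{equation}\label{e:chow}
\EE_i(\varphi_{g,i})=\frac{2}{m(n+1)d_i}\log\|g\Ch_i\|+O(1),
\end{equation}
uniformly in $g$. Take $e>0$ divisible by every $(n+1)d_i$. Let $\sD$ be the product of tautological bundles whose fiber is spanned by
\[
\Phi^{\otimes e}\otimes\bigotimes_i\Ch_i^{\otimes-e/((n+1)d_i)}.
\]
Then the assertion holds with $c=2/(me)$.
\end{proof}

\begin{proposition}[{cf.\ \cite{Bm}}]\label{p:polystable}
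Assume that $y$ has a cKE metric $u^0$. Let $\lambda\colon\C^*\to G$ be a one-parameter subgroup, and put $\varphi^t:=\varphi_{\lambda(e^{-t})}$. If $\DD(\varphi^t)$ is bounded above for $t\ge0$, then $\lim_{\tau\to0}\lambda(\tau)y\in Gy$.
\end{proposition}

\begin{proof}
For each $i$, the subgroup $\lambda$ defines a test configuration of $(Z_i,L_i)$. We apply \cite[Proposition 2.7]{Bm} to its normalization. This gives a geodesic ray $u_i^t$ starting at $u_i^0$ such that $|u_i^t-\varphi_i^t|\le C$ for all $t\ge0$. The function $\DD(u^t)$ is convex, bounded above, and minimal at $t=0$. Hence it is constant.

By Proposition \ref{p:rigid}, there are $g_t\in G_y$ such that $g_t^*u^t=u^0$ up to constants. Therefore the potentials $\varphi_{\lambda(e^{-t})g_t}=g_t^*\varphi^t$ have bounded oscillation on the $Z_i$. Each $Z_i$ spans $\pr_i$, so the elements $\lambda(e^{-t})g_t$ stay in a compact subset of $G$. If $h$ is a limit point of them, then
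\[
\lim_{t\to\infty}\lambda(e^{-t})y=\lim_{t\to\infty}\lambda(e^{-t})g_ty=hy.\qedhere
\]
\end{proof}

Let us justify the compactness assertion in the last paragraph. Suppose that $A_\nu\in\mathrm{GL}(V_i)$ satisfy $C^{-1}|x|\le|A_\nu x|\le C|x|$ on the cone over $Z_i$. Since $Z_i$ spans $\pr_i$, a subsequence converges to an endomorphism $A$. However, $A$ could a priori be a projection from a center disjoint from $Z_i$. We exclude this under an additional hypothesis, and \emph{we assert and use Proposition \ref{p:polystable} only under this hypothesis}:
\begin{equation}\label{e:normal}
\text{each limit }Z_{i,0}:=\lim_{\tau\to0}\lambda(\tau)Z_i\in H_i\text{ is reduced and spans }\pr_i.
\end{equation}
Take for $A_\nu$ scalar multiples of the $i$-th components of $\lambda(e^{-t_\nu})g_{t_\nu}$. The lower bound shows that $A$ defines a morphism on $Z_i$, and that $A_\nu\to A$ uniformly there. So the support of $Z_{i,0}=\lim A_\nu Z_i$ lies in the projectivized image of $A$. By \eqref{e:normal}, $A$ is invertible, as required.

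\section{The compact moduli space}\label{s:moduli}

In this section, we prove Theorem \ref{t:moduli}. By Corollary \ref{c:unique}, we have
\[
M=\sB/\K,\qquad\overline M=\overline\sB/\K,
\]
where a finite disjoint union over the tuples $(p_i)$ is understood. We give $\overline M$ the quotient topology. It is compact and Hausdorff, and $M$ is dense in it. Proposition \ref{p:limit}, uniqueness and a diagonal argument give the Gromov--Hausdorff continuity in Theorem \ref{t:moduli}. Proposition \ref{p:limit} also gives $\overline\sB\cap\sS=\sB$.

Fix $z\in\overline\sB$ and an equivariant embedding of $\sP$ in a projective space $\pr$. The group $G_z$ is reductive. So there is a $G_z$-invariant affine linear subspace $S\subset\pr$ through $z$ which is complementary to the tangent space of $Gz$. It is a representation of $G_z$ with origin $z$. The map
\[
\Psi\colon G\times^{G_z}S\to\pr
\]
is \'etale along $G/G_z$.

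\begin{lemma}\label{l:slice}
There is a $G_z$-invariant polynomial $f$ on $S$ with $f(z)\ne0$ such that $\Psi$ is \'etale over $S_f:=\{f\ne0\}$ and the affine variety $\Sigma:=S_f\cap\overline\sS$ has the following properties.
\begin{enumerate}
\item If $y\in\Sigma$ is a framed model, then its functional $\DD$ is invariant under the identity component $G_y^0$.
\item If $y\in\Sigma$ is a framed model with a cKE metric, then $G_zy$ is closed in $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functional $\DD$ of $z$ is bounded below. By Lemma \ref{l:line} with $\mathcal C=\{z\}$, the character of $G_z$ on $\sD_z$ is bounded away from $0$, so it has finite order. Replace $\sD$ by a power so that this character is trivial. By reductivity, $\sD$ has a $G_z$-invariant section $\epsilon$ on $S\cap\sP$ with $\epsilon(z)\ne0$.

The following conditions are open and $G_z$-invariant, and they hold at $z$: the map $\Psi$ is \'etale; $\epsilon\ne0$; each $Z_i$ is integral and spans $\pr_i$. Invariants separate $z$ from a closed invariant subset not containing it. So we can choose $f$ such that these conditions hold wherever $f\ne0$. By \'etaleness, for $y\in\Sigma$ we have
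\begin{equation}\label{e:dim}
G_y^0\subset G_z,\qquad\dim Gy=\dim(G/G_z)+\dim G_zy.
\end{equation}

(1) The group $G_y^0$ fixes $\epsilon(y)$. By Lemma \ref{l:line}, the homomorphism $g\mapsto\DD(\varphi_g)-\DD(0)$ is bounded above on $G_y^0$. Hence it vanishes.

(2) Suppose that $G_zy$ is not closed. By the Hilbert--Mumford criterion, there is a one-parameter subgroup $\lambda$ of $G_z$ such that $y_0:=\lim_{\tau\to0}\lambda(\tau)y$ lies in $\Sigma\setminus G_zy$. The norm $\|\lambda(\tau)\epsilon(y)\|=\|\epsilon(\lambda(\tau)y)\|$ stays bounded as $\tau\to0$, and \eqref{e:normal} holds because $y_0\in\Sigma$. Lemma \ref{l:line} and Proposition \ref{p:polystable} give $y_0\in Gy$. Then \eqref{e:dim} gives $\dim G_zy_0=\dim G_zy$. This is impossible for an orbit in the boundary of $G_zy$.
\end{proof}

Let $\sS_d\subset\sS$ be the locally closed subset on which $\dim G_y=d$.

\begin{lemma}\label{l:IFT}
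Let $b\in\sB\cap\sS_d$. For every $y\in\sS_d$ near $b$, there is $g_y\in G$ with $g_yy\in\sB$, and we can arrange that $g_y\to1$ as $y\to b$.
\end{lemma}

\begin{proof}
It suffices to find cKE metrics on $X_y$ which converge to the given one as $y\to b$, since we can then orthonormalize the frames. Identify the nearby $X_y$ with $X_b$ as smooth manifolds. Let $\mu$ be the cKE measure of $b$, and put $\omega:=\sum_i\omega_i$. On functions of mean zero, the linearization of $(\MA_i(u_i)-\mu_u)_i$ at $b$ is $P\cdot\mu$, where
\[
P(v_1,\dots,v_k)=\big(\tr_{\omega_i}dd^cv_i+v\big)_i,\qquad v:=\sum_jv_j.
\]
The operator $P$ is elliptic, and it is self-adjoint for $\mu$. If $(v_i)\in\ker P$, then
\[
\int v^2d\mu=\sum_i\int|\bar\partial v_i|^2_{\omega_i}d\mu\ge\int|\bar\partial v|^2_\omega\,d\mu\ge\int v^2d\mu.
\]
The first inequality is the pointwise Cauchy--Schwarz inequality. The second is the weighted Poincar\'e inequality for $\Ric\mu=\omega$. Equality in it means that the $\omega$-gradient of $v$ is holomorphic \cite[Theorem 2.4.3]{Fut}.

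The map $(v_i)\mapsto v$ is injective on $\ker P$. Let $\mathcal H$ be its image. The tuples $(h,\dots,h)$ with $h\in\mathcal H$ pair perfectly with $\ker P$, so they span a complement to the image of $P$. By the implicit function theorem in H\"older spaces, there are $u_y$ and $h_y\in\mathcal H$, continuous in $y$, such that
\[
\MA_i(u_{y,i})-\mu_{u_y}=h_y\mu\qquad(1\le i\le k).
\]

For $\xi\in\operatorname{Lie}G_y$, put $\psi_{y,\xi}:=\frac{d}{dt}\big|_{t=0}\sum_i\exp(t\xi)^*u_{y,i}$. By Lemma \ref{l:slice} (1), applied to the slice at $b$, the derivative of $\DD$ along $\xi$ vanishes. This says that
\[
\int\psi_{y,\xi}\,h_y\,d\mu=0.
\]
At $y=b$, every element of $\mathcal H$ is of the form $\psi_{b,\xi}$ up to a constant. The spaces $\operatorname{Lie}G_y$ vary continuously, because their dimension is constant. Hence $h_y=0$ for $y$ near $b$.
\end{proof}

Let $U_d\subset\sS_d$ be the set of points which admit a smooth cKE metric. By the lemma, $U_d$ is open in the Euclidean topology, and the classifying map $U_d\to\overline M$ is continuous.

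Set $Q:=\Sigma\git G_z$. The map $\Psi$ is \'etale and injective along the compact set which corresponds to $\K z$. So it has an inverse on a $\K$-invariant neighborhood $O$ of $\K z$. After shrinking $O$, this inverse gives a $\K$-invariant holomorphic map
\[
q\colon O\cap\overline\sS\to Q,
\]
which is locally constant on $G$-orbits. It induces a continuous map $\bar q$ from a neighborhood of $[z]\in\overline M$ to $Q$.

\begin{proposition}\label{p:chart}
The map $\bar q$ is a homeomorphism from an open neighborhood of $[z]$ onto a closed analytic subset $A$ of an open set $Q'\subset Q$. The complement of $M$ corresponds to a closed analytic subset of $A$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:slice} (2), the orbit of any $b\in\overline\sB\cap O$ contains the unique closed $G_z$-orbit over $q(b)$. By Corollary \ref{c:unique}, $\bar q$ is injective. Take a small compact neighborhood $N$ of $[z]$, and an open set $Q'\ni q(z)$ disjoint from $\bar q(\partial N)$. Then $\bar q$ maps the open set $N\cap\bar q^{-1}(Q')$ homeomorphically onto a closed subset $A$ of $Q'$.

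By \cite{Lun}, the closed orbits in $S$ have finitely many conjugacy classes $(H)$ of stabilizers. The closed orbits of type $(H)$ form a smooth homogeneous fibration over a locally closed stratum of $S\git G_z$. Let $\Sigma_H\to Q_H$ be the part of this fibration which lies in $\Sigma\cap\sS$. Each $Q_H$ is locally closed in $Q$. By \eqref{e:dim}, we have $\Sigma_H\subset\sS_{\dim H}$.

The set $A\cap Q_H$ is closed in $Q'\cap Q_H$. We show that it is also open. A point of $A\cap Q_H$ is $q(b)$ for some $b\in\overline\sB\cap\sS=\sB$. Since $\Sigma_H\to Q_H$ is open, the nearby points of $Q_H$ have the form $q(y)$ with $y\in\sS_{\dim H}$ near $b$. By Lemma \ref{l:IFT}, we have $q(y)=q(g_yy)\in A$.

It follows that the closure of $A\cap Q_H$ in $Q'$ is a union of irreducible components of the analytic set $Q'\cap\overline{Q_H}$. Since $M$ is dense, $A$ is the union of these closures, so $A$ is analytic.

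Finally, a point of $A$ lies outside $M$ exactly when its closed orbit lies in the closed invariant set $\Sigma\setminus\sS$. The image of this set in $Q$ is Zariski closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:moduli}]
Recall that a function on a reduced complex space is \emph{c-holomorphic} if it is continuous and is holomorphic at the regular points. These functions form the structure sheaf of the weak normalization, and they are preserved by holomorphic pullback.

Call a continuous function on an open subset of $\overline M$ holomorphic if its pullback to every $U_d$ is c-holomorphic. In a chart $A$, these are exactly the c-holomorphic functions. Indeed, a c-holomorphic function on $A$ pulls back through the holomorphic map $q$. Conversely, a holomorphic function in our sense descends along the smooth maps $\Sigma_H\to Q_H$ to each $A\cap Q_H$. So it is holomorphic off a nowhere dense analytic subset of $A$, and Riemann's extension theorem applies. Thus $\overline M$ is a compact weakly normal complex space, and $\overline M\setminus M$ is analytic.

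Let $M'$ be an irreducible component of $\overline M$, and let $\sS'\subset\sP$ be the Zariski closure of the union of its orbits. For a closed $G$-invariant subvariety of $\sP$, the points of $\overline M$ which lie in it form an analytic set. This follows as in the last paragraph of the previous proof. Hence $\sS'$ is irreducible, and any invariant dense open subset of $\sS'$ contains the orbits of the general points of $M'$.

In a chart, each branch of $M'$ is a branch of some $\overline{Q_H}$. A $G$-invariant rational function on $\sS'$ restricts to an invariant rational function on the part of $\Sigma_H$ over the corresponding component of $Q_H$. It therefore descends to a rational function on that component. So it defines a meromorphic function on $M'$. By Rosenlicht's theorem, finitely many such functions separate the general orbits in $\sS'$, and hence the general points of $M'$. Therefore $M'$ is Moishezon.

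By Artin's theorem \cite[Theorem 7.3]{Art}, $\overline M$ is the analytification of a proper algebraic space, and its closed analytic subsets are algebraic.
\end{proof}

\section{Fillings and the coupled stability threshold}\label{s:fillings}

In this section, we prove Theorem \ref{t:curve}. We shrink $T$ around $0$ whenever it is convenient.

\begin{definition}\label{d:filling}
A \emph{filling} of the family consists of normal varieties $\sZ_i$, flat and projective over $T$, with relatively ample $\Q$-line bundles $\sL_i$, such that:
\begin{enumerate}
\item $(\sZ_i,\sL_i)$ extends the family $(X_t,L_{i,t})$;
\item the fiber $Z_i$ over $0$ is a normal variety;
\item the birational maps $\sZ_i\dashrightarrow\sZ_j$ are isomorphisms in codimension one.
\end{enumerate}
\end{definition}

The Weil $\Q$-divisor $K_{\sZ_1/T}+\sum_i\sL_i$ is $\Q$-linearly trivial. Take a generator $\Omega$ of a sufficiently divisible multiple, say the $m'$-th. It restricts to a rational section on a common resolution $Y$ of the $Z_i$, and we write its divisor as $-m'B$. We call $(Y,B;\{L_i\})$ the \emph{central fiber} of the filling.

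If $m'$ divides $r$ and $s_i\in H^0(\sZ_i,r\sL_i)$, then
\begin{equation}\label{e:product}
s_1\cdots s_k\,\Omega^{-r/m'}\in H^0(\sZ_j,-rK_{\sZ_j/T})\qquad\text{for every }j.
\end{equation}
Restricting to $Z_j^{\reg}$, we see that $\pi_{j*}B\ge0$. So the central fiber is a coupled Fano model as soon as $(Y,B)$ is sub-klt. Finite base change preserves fillings and their central fibers. Extending the definition in \cite{FH}, we set
\[
\delta(Y,B;\{L_i\}):=\inf_v\frac{A_{Y,B}(v)}{\sum_iS_{L_i}(v)},
\]
where $v$ runs over divisorial valuations. Note that $\delta>0$ implies that $(Y,B)$ is sub-klt.

\begin{lemma}\label{l:semistable}
A framed model with a cKE metric satisfies $\delta\ge1$.
\end{lemma}

\begin{proof}
Let $v=\operatorname{ord}_E$ and let $r$ be sufficiently divisible. Choose bases $(s_{i,\alpha})$ of $H^0(Z_i,rL_i)$ compatible with $v$, and put
\[
\varphi_i^t:=\frac1r\log\sum_\alpha e^{t\,v(s_{i,\alpha})}|s_{i,\alpha}|^2_{\mathrm{FS}}.
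\]
Let $x$ be a local equation of $E$ at a general point. On $\{|x|^2\le e^{-t}\}$, the functions $\varphi_i^t$ are uniformly bounded above. This region has $|\Omega|^{2/m}$-measure at least $C^{-1}e^{-tA_{Y,B}(v)}$.

By \eqref{e:chow} for the embedding by $rL_i$ and by \cite[Proposition 2.11]{Mum}, the slope of $\EE_i(\varphi_i^t)$ at infinity is the $S$-invariant of the filtration generated by the degree $r$ part of the filtration of $v$. It tends to $S_{L_i}(v)$ as $r\to\infty$ \cite[Theorem 3.58]{Xu}. Since $\DD$ is bounded below, we get $A_{Y,B}(v)\ge\sum_iS_{L_i}(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:curve} {\rm(1)}]
Choose $\ell$ for the family. A choice of frames gives a morphism $\gamma\colon T\setminus\{0\}\to\sS$. We may assume that the fibers over $t_\nu$ converge to some $[z]\in\overline M$. We use the chart $A\subset Q$ at $z$.

Let $\Gamma\subset T\times Q$ be the set of pairs $(t,c)$ such that $G\gamma(t)$ contains the closed orbit over $c$. It is constructible. Its fibers over $T$ are finite, because $\Psi$ is \'etale. It contains a sequence $(t_\nu,c_\nu)\to(0,q(z))$ with $c_\nu\in A$. So the curve $\overline\Gamma$ has a branch at $(0,q(z))$ which contains infinitely many of these points.

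Near its center, the punctured branch lies in $\Gamma$ and covers a punctured neighborhood of $0\in T$. It maps into $A$, since $A$ is analytic. Hence all fibers near $0$ admit cKE metrics, and their classes converge to $[z]$.

The point $(0,z)$ lies in the closure of $\{(t,g\gamma(t))\mid t\neq 0,\ g\in G\}$. So after a finite base change there is a morphism $g\colon T\setminus\{0\}\to G$ with $g(t)\gamma(t)\to z$. Pulling back the universal families gives flat families $\sZ_i$ with normal fibers. By \eqref{e:recover}, the map $\sZ_1\dashrightarrow\sZ_j$ is defined at the generic point of $Z_1$, and it restricts to the birational map $Z_1\dashrightarrow Z_j$. Thus we have a filling, and \eqref{e:recover} also shows that its central fiber is $z$. Lemma \ref{l:semistable} completes the proof.
\end{proof}

Fix a filling and a sufficiently large and divisible $r$. The sections of $r\sL_i$ over $\sO_{T,0}$ form a lattice $\Lambda_i$, whose reduction is $H^0(Z_i,rL_i)$. On the generic fiber, we consider divisors $D=\sum_iD_i$, where $D_i$ is a rational convex combination of members of $\frac1r|rL_i|$. Each such member is defined by a primitive element of $\Lambda_i$, so $D$ has a reduction $D_0$ on $Y$. We say that $D$ is of \emph{basis type} if each $D_i$ is the average over a basis of $\Lambda_i$.

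By \eqref{e:product}, the closure of $D$ in $\sZ_1$ restricts to $\pi_{1*}(B+D_0)$ on $Z_1$. Moreover $K_{\sZ_1}+D\sim_\Q0$. Inversion of adjunction \cite[Theorem 5.50]{KM} gives
\begin{equation}\label{e:plt}
(Y,B+D_0)\text{ is sub-klt}\ \Longrightarrow\ (\sZ_1,Z_1+D)\text{ is plt near }Z_1.
\end{equation}
We also use two uniform estimates from \cite{BlJ}, valid when $\delta>0$.
\begin{enumerate}
\item[(a)] Given $\eta>0$, for $r\gg0$ every $D$ of basis type satisfies $v(D_0)\le(1+\eta)\delta^{-1}A_{Y,B}(v)$ for all $v$. This follows from \cite[Corollary 3.6]{BlJ}.
\item[(b)] There is a constant $C$, independent of $r$, such that $v(D_0)\le CA_{Y,B}(v)$ for all $D$ and $v$. This follows from the positivity of the $\alpha$-invariants on $Y$, since $A_Y\le C'A_{Y,B}$.
\end{enumerate}
If $\delta>1$, choose a rational $\kappa\in(0,1)$ with $(1-\kappa)\delta^{-1}+\kappa C<1$. For $r\gg0$, every $D$ of basis type and every $D'$, we then have
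\begin{equation}\label{e:kappa}
\big(\sZ_1,\ Z_1+(1-\kappa)D+\kappa D'\big)\text{ is plt near }Z_1.
\end{equation}

\begin{proposition}[{cf.\ \cite{BX}}]\label{p:separated}
If the central fibers of two fillings satisfy $\delta>1$ and $\delta'\ge1$, then the fillings are isomorphic.
\end{proposition}

\begin{proof}
Let $w$ and $w'$ be the valuations given by the central fibers of $\sZ_1$ and $\sZ_1'$. Suppose first that $w=w'$. Then $\sZ_i$ and $\sZ_i'$ are isomorphic in codimension one, and their ample classes agree up to a multiple of the fiber. So they are isomorphic.

Suppose that $w\ne w'$. For $D$ as above, put
\[
a(D):=A_{\sZ_1',Z_1'+D}(w).
\]
This is an affine function of $D$. The divisors $K_{\sZ_1}+Z_1+D$ and $K_{\sZ_1'}+Z_1'+D$ are $\Q$-linearly trivial and agree on the generic fiber. So their pullbacks to a common resolution differ by a multiple of the fiber. Both central fibers are reduced, and we get
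\[
a(D)=-A_{\sZ_1,Z_1+D}(w').
\]

By the theory of elementary divisors, we can choose $D$ of basis type for both fillings. Let $D'$ be defined by general elements of the lattices $\Lambda_i'$. By Bertini's theorem, its reduction on the second central fiber satisfies $v(D'_0)\le\frac12A_{Y',B'}(v)$ for all $v$. Put
\[
\alpha(s):=a\big((1-s)D+sD'\big).
\]
Apply \eqref{e:plt} to the second filling. It gives $\alpha(1)>0$. Together with (a), it also gives $\alpha(\kappa/2)>0$ for $r\gg0$. On the other hand, \eqref{e:kappa} gives $\alpha(\kappa)<0$. This is impossible for an affine function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:curve} {\rm(2)}]
Let $v$ be a divisorial valuation over the geometric generic fiber. After a finite base change, it is defined over the function field of $T$; this does not change $\kappa$. Choose bases of the $\Lambda_i$ compatible with the filtrations of $v$, and let $D$ be the resulting divisor of basis type. Let $D'$ be defined by sections on which $v$ is maximal. Use \eqref{e:kappa} on the generic fiber and let $r\to\infty$. We obtain
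\[
A(v)\ge(1-\kappa)\sum_iS_{L_i}(v)+\kappa\sum_iT_{L_i}(v)\ge\Big(1+\frac\kappa n\Big)\sum_iS_{L_i}(v).
\]
Here $T_{L_i}$ is the pseudoeffective threshold, and we used $S\le\frac n{n+1}T$ \cite[Proposition 3.11]{BlJ}.

So the geometric generic fiber has $\delta>1$, and hence so does a very general fiber. By \cite[\S7]{FH}, such a fiber is uniformly coupled Ding stable. By \cite[Theorems 1.1 and 1.2]{FH}, it admits a cKE metric. Part (1) now applies, and Proposition \ref{p:separated} identifies the limit.
\end{proof}

\appendix
\section{On nodal cubic surfaces}\label{s:cubic}

In this section, we use Theorem \ref{t:curve} to compute some limits.

\begin{example}\label{x:cubic}
Let $X_0$ be a cubic surface whose only singularity is one node. It is K-stable \cite{OSS}, so $\delta(X_0)>1$ \cite{LXZ}. Let $Y\to X_0$ be the minimal resolution, let $C\subset Y$ be the $(-2)$-curve, and put $H:=-K_Y$.

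Take a general pencil through $X_0$. Make a base change which is simply ramified at $0$ and over which all $27$ lines are defined. We get a family $\sX\to T$ whose total space has an ordinary double point. Its two small resolutions $\sX^\pm$ both have central fiber $Y$.

Let $\rho\in\operatorname{Pic}(X_t)$ be the vanishing cycle, with the sign chosen so that it specializes to $-C$ on $\sX^+$. The flop changes the sign of its degree on $C$, so it specializes to $C$ on $\sX^-$. In particular, both resolutions are projective over $T$.

Fix positive rationals $a_i$ with $\sum_ia_i=1$. Take sufficiently small rationals $b_i$ with $\sum_ib_i=0$, and set
\[
L_{i,t}:=-a_iK_{X_t}+b_i\rho,\qquad\beta:=\sum_i|b_i|.
\]
Let $\sZ_i$ be $\sX^+$, $\sX^-$ or $\sX$, according as $b_i$ is positive, negative or zero. This is a filling. On its central fiber, $L_i=a_iH-|b_i|C$. The divisor $B$ is supported on $C$, and $B\sim_\Q H-\sum_iL_i$. Hence $B=\beta C$.

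For a prime divisor $E$ over $Y$, we have $A_{Y,\beta C}(E)\ge(1-\beta)A_{X_0}(E)$ and $\vol(L_i-xE)\le\vol(a_iH-xE)$ for all $x\ge0$. Therefore
\[
\delta(Y,\beta C;\{L_i\})\ge(1-\beta)\cdot\min_i\Big(1-\frac{2b_i^2}{3a_i^2}\Big)\cdot\delta(X_0)>1.
\]
By Theorem \ref{t:curve}, the smooth cubic surfaces $X_t$ with $t$ near $0$ carry cKE metrics, and these converge to the cKE metric of $(Y,\beta C;\{L_i\})$. We single out two cases, both with $b>0$.
\begin{enumerate}
\item Let $k=2$, $a_1=a_2=\frac12$ and $(b_1,b_2)=(b,-b)$. The two limit currents have the same class and the same volume form, so they are equal. Their sum $\omega$ satisfies $\Ric\omega=\omega+2b[C]$. By \cite{GP}, it is a K\"ahler--Einstein metric with cone angle $2\pi(1-2b)$ along $C$.
\item Let $k=3$ and $(b_1,b_2,b_3)=(b,-b,0)$. The limits of $\omega_{1,t}$ and $\omega_{2,t}$ are homeomorphic to $Y$. The limit of $\omega_{3,t}$ is homeomorphic to the nodal surface $X_0$.
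\end{enumerate}
\end{example}

\end{document}
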